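\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BC{\mathbb C}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\PSL{\mathrm{PSL}}
\def\Sym{\mathrm{Sym}}\def\Gal{\mathrm{Gal}}\def\tr{\operatorname{tr}}
\def\Ht{\operatorname{ht}}\def\Re{\operatorname{Re}}
\def\Ga{\Gamma}\def\La{\Lambda}\def\la{\lambda}\def\ka{\kappa}
\def\cK{\mathcal K}\def\cG{\mathcal G}\def\cJ{\mathcal J}
\def\cC{\mathcal C}\def\cO{\mathcal O}\def\cF{\mathcal F}
\def\cS{\mathcal S}\def\cB{\mathcal B}\def\cH{\mathcal H}
\def\t{\mathsf T}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

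\begin{document}

\title[Recovering 1-cusped manifolds from scattering poles]{Recovering 1-cusped hyperbolic surfaces and knot complements from their scattering poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two 1-cusped hyperbolic surfaces whose scattering functions have the same poles are commensurable, unless both are non-arithmetic with invariant trace field $\BQ$. Nothing is assumed about eigenvalues, lengths or areas. The same conclusion holds for two hyperbolic knot complements when one of the trace fields meets its complex conjugate in a real field. In these cases the spectral data distinguish the knot from all other knots, up to mirror image. The proof reconstructs the horoball packing from the functional equations of Eisenstein series twisted by symmetric powers of a Galois conjugate of the holonomy.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

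\section{Introduction}

For a cusped hyperbolic manifold, Kac's problem of hearing a shape \cite{Kac} comes with two kinds of data: the eigenvalues of the Laplacian and the poles of the scattering determinant. Following \cite{GR,GPS}, we call two such manifolds \emph{isopolar} if the poles agree, and \emph{isospectral} if the eigenvalues agree as well. Garoufalidis and Reid \cite{GR} built isospectral 1-cusped 3-manifolds as covers of a common 1-cusped manifold. Their examples are isopolar for a simple reason: passing to a 1-cusped cover does not change the scattering poles. Our purpose is to prove the converse, that isopolarity forces a common quotient.

\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be isopolar orientable hyperbolic surfaces or $2$-orbifolds of finite area, and suppose that $M_1$ has one cusp. Then $M_1$ and $M_2$ are commensurable, unless both are non-arithmetic with invariant trace field $\BQ$.

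In particular, if the invariant trace field of $M_1$ is not $\BQ$, then a finite area $M_2$ is isopolar with $M_1$ if and only if it has one cusp and the two cover a common orbifold.
\end{theorem}

Commensurability is allowed to reverse orientation. It is the most that can be expected, since the poles do not even determine the area. The case left open involves only countably many surfaces.

Whether isospectral hyperbolic $2$- and $3$-manifolds must be commensurable is a question that goes back to Reid \cite{Reid}. The answer is yes for arithmetic manifolds \cite{Reid,CHLR}, and a generic closed surface is determined by its spectrum \cite{Wo}. For finite area surfaces, M\"uller \cite{Mu} showed that eigenvalues and poles together determine the length spectrum, and hence the surface up to finitely many choices. These results depend on the lengths of closed geodesics, which the poles alone do not provide. The scattering matrix by itself has been regarded as too small for the inverse problem. Zelditch \cite{Ze} gave non-isometric surfaces that share one, and Isozaki, Kurylev and Lassas \cite{IKL} recover the metric only after enlarging it to an operator on all Fourier modes of the cusp. Theorem \ref{main} answers Reid's question for 1-cusped surfaces, outside the stated exception, using one meromorphic function.

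In \cite{GR} it is also shown that ten 1-cusped $3$-manifolds of small volume, including three knot complements, are determined by their spectral data. Our method gives a general result for knots.

\begin{theorem}\label{knots}
Let $M_1$ and $M_2$ be isopolar hyperbolic knot complements in $\BZ/2$-homology $3$-spheres. If the trace field $k$ of $M_1$ satisfies $k\cap\bar k\subset\BR$, then $M_1$ and $M_2$ cover a common 1-cusped orbifold.
\end{theorem}

The condition holds, for instance, whenever $[k:\BQ]$ is odd.

\begin{corollary}\label{hear}
Let $K\subset S^3$ be a hyperbolic knot whose trace field satisfies $k\cap\bar k\subset\BR$. Up to mirror image, at most three hyperbolic knots in $S^3$ have complements isopolar with that of $K$. Only $K$ does if $K$ is not fibered. In all cases, only $K$ has a complement isospectral with that of $K$.
\end{corollary}

Here is the idea. The scattering function is a Dirichlet series that records the sizes of the horoballs, but not their positions. An identity between two such series survives when each size is weighted by a power of one of its Galois conjugates. The weighted series is a corner entry of the scattering matrix of a non-unitary flat bundle, and the other entries are moments of the positions. The functional equation inverts this matrix, so that knowledge of one corner gives knowledge of the opposite corner of the inverse. Repeating this recovers all the moments, up to an explicit ambiguity (Sections \ref{sec.twist} and \ref{sec.moments}). The denominators of the moments then locate a positive proportion of the horoballs (Section \ref{sec.horo}).

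\section{What do the scattering poles see?}

We treat both dimensions together. Let $F=\BR$ and $n=1$, or $F=\BC$ and $n=2$, and put $G=\SL_2(F)$. For trace fields and arithmeticity we refer to \cite{MR}.

\subsection{The scattering function}
Write $n(t)=\mat1t01$. Let $\Ga<G$ be a lattice containing $-I$ with a single cusp, at $\infty$, whose stabilizer is $\Ga_\infty=\pm n(\La)$ for a lattice $\La\subset F$ of covolume $|\La|$. An element $\gamma=\mat abcd\in\Ga$ with $c\neq0$ gives a cusp point $x=a/c$, and $x$ determines $c=c(x)$ up to sign. Let $\cC(\Ga)$ be the set of cusp points in a fundamental parallelogram $\cF$ for $\La$. It is in bijection with the non-trivial double cosets of $\Ga_\infty$. The scattering function is
$$
\phi(s)=\frac{\pi^{n/2}\,\Gamma(s-n/2)}{\Gamma(s)}\,\frac{D(s)}{|\La|},
\qquad D(s)=\sum_{x\in\cC(\Ga)}|c(x)|^{-2s}.
$$
It is meromorphic of finite order, satisfies $\phi(s)\phi(n-s)=1$, and has a simple pole at $s=n$. With $h$ cusps, the scattering determinant has the same properties of growth and symmetry, and is the $h$-th power of the gamma factor times a Dirichlet series. See \cite{Iw,Mu} and \cite[Ch.~6]{EGM}. The number of $x\in\cC(\Ga)$ with $|c(x)|\le X$ is $\asymp X^{2n}$.

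Conjugating by an upper triangular matrix, we \emph{normalize} $\Ga$ so that the least value of $|c|$ is $1$ and is attained by an element $\gamma_0=\mat0{-1}1{*}$. Then $\Ga<\SL_2(k)$, where $k$ is the trace field. Indeed, $\omega=\tr n(\omega)\gamma_0-\tr\gamma_0$ lies in $k$ for $\omega\in\La$, and $I,n(\omega),\gamma_0,n(\omega)\gamma_0$ form a basis of $M_2(k)$ when $\omega\ne0$.

\begin{definition}
Two manifolds are \emph{isopolar} if their scattering determinants have the same poles, with the same orders.
\end{definition}

Manifolds that are isospectral in the sense of \cite[Def.~2.1]{GR} are isopolar, and have the same volume by the Weyl law. A 1-cusped cover of an orbifold has the same horoballs as the orbifold, hence the same Eisenstein series and the same poles (compare \cite[\S2.2]{GR}).

\begin{lemma}\label{samephi}
If $\Ga_1$ has one cusp and $\Ga_2$ is isopolar with it, then $\Ga_2$ has one cusp, and $\phi_1=\phi_2$ once both groups are normalized.
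\end{lemma}

\begin{proof}
By the functional equation the zeros also agree, so $\phi_1/\phi_2$ is the exponential of a polynomial. As $s\to+\infty$ it is asymptotic to $Cs^{n(h-1)/2}t^s$ for constants $C$ and $t$, where $h$ is the number of cusps of $\Ga_2$. Hence $h=1$ and $\phi_1/\phi_2=Ct^s$. After normalizing, $t=1$ and $C>0$. The functional equation gives $C=1$.
\end{proof}

\subsection{Two arithmetic lemmas}
We use strong approximation in the following form \cite{We}. If a lattice lies in $\SL_2(k)$, where the number field $k$ is its invariant trace field, then it surjects onto $\SL_2(\cO_k/\ell)$ for all large primes $\ell$. For the manifolds in Theorem \ref{knots}, the trace field and the invariant trace field coincide \cite[\S4.2]{MR}.

\begin{lemma}\label{field}
In Theorem \ref{knots}, the trace field of $M_2$ is $k$ or $\bar k$.
\end{lemma}

\begin{proof}
Let $L$ be a Galois number field containing the two trace fields, let $H_i<\Gal(L/\BQ)$ be the subgroups fixing them, and let $j$ be complex conjugation. Fix a prime $\mathfrak l$ of $L$ over a large completely split prime. To a non-zero lower left entry $c$ of $\Ga_i$ attach the set
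$$\{\tau\in\Gal(L/\BQ):\tau(c\bar c)\equiv0\bmod\mathfrak l\}=\Omega\cup\Omega j,\qquad \Omega=\{\tau:\tau(c)\equiv0\bmod\mathfrak l\}.$$
The set $\Omega$ is a union of cosets $\tau H_i$, and each single coset occurs by strong approximation. So the minimal non-empty sets obtained in this way are the sets $\tau(H_i\cup H_ij)$.

By Lemma \ref{samephi}, the numbers $c\bar c$ are the same for both groups. After replacing $\Ga_2$ by $\bar\Ga_2$ if necessary, we get $H_1\cup H_1j=H_2\cup H_2j$. If $H_1\ne H_2$, then $H_2$ meets $H_1j$, so this set is stable under left multiplication by $\langle H_1,j\rangle$. Then $H_1$ has index two in $\langle H_1,j\rangle$, and $k=\bar k$. This is impossible, since $k$ is not real.
\end{proof}

Let $\Ht$ denote the multiplicative Weil height.

\begin{lemma}\label{height}
If $\Ga$ has algebraic entries, there is a constant $C$ such that the entries of each $\gamma\in\Ga$ have height at most $C\|\gamma\|^C$.
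\end{lemma}

\begin{proof}
Cut the geodesic from a base point $o$ to $\gamma o$ into pieces of bounded length and excursions into the cusp. An excursion of length $l$ contributes a translation $n(\omega)$ with $|\omega|\ll e^{l/2}$. Thus $\gamma$ is a product of $O(1+\log\|\gamma\|)$ elements of a fixed finite set and of translations $n(\omega_i)$ with $\sum\log(2+|\omega_i|)\ll1+\log\|\gamma\|$. Finally, $\Ht(\omega)\ll1+|\omega|$ on $\La$.
\end{proof}

\subsection{The main step}\label{sub.main}
Theorems \ref{main} and \ref{knots} will follow from the next statement.

\begin{theorem}\label{core}
Let $\Ga_1,\Ga_2$ be normalized, with algebraic entries and $\phi_1=\phi_2$. Suppose that one of the following holds.
\begin{itemize}
\item $n=1$, and the invariant trace field of $\Ga_2$ is not $\BQ$.
\item $n=2$, and the trace fields and invariant trace fields of both groups all equal one field $k$, with $k\cap\bar k\subset\BR$.
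\end{itemize}
Then $\Ga_2$ is commensurable with a conjugate of $\Ga_1$ in $\GL_2(F)$.
\end{theorem}

We fix notation for the proof. Let $L$ be a Galois number field containing all the entries. Put $\cG=(L\cap\BR)^*/\pm1$ if $n=1$, and $\cG=k^*/\pm1$ if $n=2$. In both cases $c\mapsto|c|$ is injective on $\cG$, because $|c|=1$ gives $\bar c=1/c\in k$ when $n=2$.

Choose $\sigma\in\Gal(\bar\BQ/\BQ)$ as follows. If $n=1$, it is non-trivial on the invariant trace field of $\Ga_2$. If $n=2$, the cusp shape $\tau\in k$ of $\Ga_2$ is neither real nor quadratic, and we take $\sigma(\tau)\notin\{\tau,\bar\tau\}$. Write $\iota_0=\sigma$, $\iota_1=\mathrm{id}$ and, if $n=2$, $\iota_2$ for complex conjugation. For each of the two groups, the restriction of $\sigma$ to $\La$ extends to an $\BR$-linear map
$$\hat\sigma(t)=\sum_{\nu=1}^n\alpha_\nu\iota_\nu(t),\qquad\text{and we put}\qquad\delta(x)=\sigma(x)-\hat\sigma(x).$$
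Then $\delta$ vanishes on $\La$. The $\alpha_\nu$ lie in $L$, and those of $\Ga_2$ are non-zero.

\section{Twisting the Eisenstein series by a Galois conjugate}\label{sec.twist}

\subsection{Moments}
Let $\cK$ be the set of formal sums $\sum_{c\in\cG}f_c[c]$, with $f_c\in\BC$, for which there is a $C$ such that $\sum|f_c||c|^{-C}<\infty$ and $\Ht(c)\le|c|^C$ for all but finitely many $c$ in the support. Each non-zero sum has a single term with least $|c|$, and geometric series show that $\cK$ is a field. It has commuting automorphisms
$$T_\nu[c]=\iota_\nu(c)^{-2}[c]\qquad(0\le\nu\le n).$$
They all agree on the subfield $\cK_0$ of sums supported on $\cG_0=\{c:\iota_0(c)^2=\dots=\iota_n(c)^2\}$, and we write $T$ for their common restriction. Elements of $\cG_0$ are real, and satisfy $\sigma(c)=\pm c$.

We identify a matrix $m=(m_{ij})_{i,j\ge0}$ with the series $\sum m_{ij}\xi^i\eta^j$. The \emph{moment matrix} of $\Ga$ is
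$$
m=\frac1{|\La|}\sum_\gamma[c]\,\exp\big(\xi\,\delta(\gamma\infty)+\eta\,\delta(\gamma^{-1}\infty)\big),
$$
summed over the non-trivial double cosets. It is symmetric, as we see from $\gamma\mapsto\gamma^{-1}$. Its entries lie in $\cK$ by Lemma \ref{height}, since each double coset has a representative with $\|\gamma\|\ll|c|$. The equality $\phi_1=\phi_2$ says exactly that the two moment matrices have the same entry $m_{00}$.

Put
$$\cJ_p(u)=\sum_{i\ge0}\frac{u^i}{i!\;p(p-1)\cdots(p-i+1)}=1+\frac up+\cdots.$$
For any matrix $m$ over $\cK$, and indeterminates $\ka,p_1,\dots,p_n$, define
\begin{equation}\label{defK}
K=\cJ_\ka(\xi\eta T_0)\prod_{\nu=1}^n\cJ_{p_\nu}(\alpha_\nu^2\xi\eta T_\nu)\;m .
\end{equation}
When $\ka$ is given a value in $\BZ_{\ge0}$, we keep only the indices $0\le i,j\le\ka$.

For such a $\ka$, consider the characters of $F^*$ given by $\chi(t)=|t|^{p_1}\operatorname{sgn}(t)^\ka$ if $n=1$, and by $\chi(t)=t^{p_1}\bar t^{\,p_2}$ with $p_1-p_2\in\ka+2\BZ$ if $n=2$. With $p_1-p_2$ fixed, they form a family parametrized by $z=\ka+\sum p_\nu$, which we take in $\BC\setminus\BZ$. Let $\chi^\vee$ have exponents $-2-p_\nu$, so that
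$$z^\vee=2\ka-2n-z.$$
The substitution $[c]\mapsto\chi(c)\sigma(c)^\ka$ turns $K$ into a matrix $K(\chi)$ of holomorphic functions for $\Re z\ll0$.

A polynomial identity among the entries of such matrices $K$ holds for a given $\ka$ if and only if it holds after this substitution. To see this, clear denominators in the $p_\nu$ and look at the term with least $|c|$ as $z\to-\infty$. When $n=2$, infinitely many values of $p_1-p_2$ suffice.

Let $R$ be the matrix of size $\ka+1$ whose non-zero entries are $R_{i,\ka-i}=(-1)^i$, so that $(RXR^\t)_{ij}=(-1)^{i+j}X_{\ka-i,\ka-j}$.

\begin{proposition}\label{FE}
For the moment matrix of $\Ga$, each $K(\chi)$ continues meromorphically to $z\in\BC\setminus\BZ$, and
\begin{equation}\label{fe}
K(\chi^\vee)=\varpi(\chi)\,R\,K(\chi)^{-\t}R^\t ,
\end{equation}
where the non-zero meromorphic function $\varpi$ depends on $n$ and $\ka$ but not on $\Ga$.
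\end{proposition}

We call a matrix $m$ over $\cK$ with $m_{00}\neq0$ \emph{reflexive} if it satisfies the conclusion of Proposition \ref{FE}, with the same functions $\varpi$.

\subsection{Proof of Proposition \ref{FE}}
Eisenstein series with non-unitary twists are studied in \cite{JO,DM,FP}. We need the whole scattering matrix for a twist that is unipotent at the cusp, so we give a proof. The Bessel series arise as they do for Niebur's Poincar\'e series \cite{Ni}. The continuation combines the Lax--Phillips compactness argument \cite{LP} with Bernstein's principle \cite{BL}.

\smallskip\noindent\emph{The series.}
Let $V=\Sym^\ka\BC^2$ and $\rho=\Sym^\ka\circ\sigma$, and write $\rho(n(t))=e^{\sigma(t)N}$. Let $U$ be the maximal compact subgroup of $G$. Let $V'$ be its character of weight $0$ or $1$, according to the parity of $\ka$, if $n=1$, and its irreducible representation of dimension $|p_1-p_2|+1$ if $n=2$. Up to a scalar there is one $U$-equivariant function $f_\chi:G\to V'$ that depends only on the bottom row and is homogeneous of degree $\chi$ in it. We fix its value at the identity independently of $z$. The same $V'$ serves for $\chi^\vee$. The Casimir operator $\Omega$, with its sign chosen to be negative on high frequencies, has the same eigenvalue $q(\chi)$ on $f_\chi$ and $f_{\chi^\vee}$. Put $s=(\ka-z)/2$. Then $q$ is quadratic in $s$, with positive leading coefficient.

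Let $\mathsf E_\nu$ and $\mathsf F_\nu$ be the left derivatives along $\mat0100$ and $\mat0010$. When $n=2$, they are holomorphic for $\nu=1$ and antiholomorphic for $\nu=2$. Then $\mathsf E_\nu\mathsf F_\nu^if_\chi=i(p_\nu-i+1)\mathsf F_\nu^{i-1}f_\chi$. Therefore the finite sum
$$W_\chi=\prod_{\nu=1}^n\cJ_{p_\nu}(\alpha_\nu N\mathsf F_\nu)f_\chi$$
satisfies $\mathsf E_\nu W_\chi=\alpha_\nu NW_\chi$, that is, $W_\chi(n(t)g)=e^{\hat\sigma(t)N}W_\chi(g)$. Also $\Omega W_\chi=q(\chi)W_\chi$.

Give the flat bundle of $\rho$ a metric for which the frame $e^{\hat\sigma(t)N}\Sym^\ka\mathrm{diag}(y^{1/2},y^{-1/2})$ is orthonormal at the points $(t,y)$ with $y\geq1$. In this frame the flat connection has constant coefficients with respect to $dt/y$ and $dy/y$. So parallel transport distorts the metric at most exponentially. Moreover $\Omega$, acting on sections twisted by $V'$, is $-\nabla^*\nabla$ plus bounded terms of lower order, for a metric connection $\nabla$. The function $W_\chi$ has size $y^{\Re s+O(1)}$. Hence, for $v\in V$ and $\Re s$ large,
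$$E(g)=\sum_{\gamma\in\Ga_\infty\backslash\Ga}\rho(\gamma)^{-1}W_\chi(\gamma g)v$$
converges. In the cusp, $E-W_\chi v$ and its derivatives are $O(y^{-\Re s+O(1)})$.

\smallskip\noindent\emph{The constant term.}
This is the mean of $e^{-\hat\sigma(t)N}E(n(t)g)$ over $F/\La$. Write $\gamma=n(a/c)w_cn(d/c)$ with $w_c=\mat0{-1/c}c0$. The double coset of $\gamma$ contributes $|\La|^{-1}$ times
\begin{equation}\label{term}
e^{-\delta(d/c)N}\Big(\int_Fe^{-\hat\sigma(t)N}\rho(w_c)^{-1}W_\chi(w_cn(t)g)\,dt\Big)e^{-\delta(a/c)N}v .
\end{equation}
Let $v_0=e_2^\ka$ and $v_i=N^iv_0$. Let $\Pi$ send $v_\ka$ to $(-1)^\ka\ka!\,v_0$ and kill the other $v_i$. Encode the endomorphism $\sum k_{ij}N^j\Pi(-N)^i$ by $\sum k_{ij}\xi^i\eta^j$. Left multiplication by $N$ becomes $\eta$, and right multiplication becomes $-\xi$. Evaluating on the basis shows that $\rho(w_c)^{-1}$ becomes $\sigma(c)^\ka\cJ_\ka(\xi\eta\,\sigma(c)^{-2})$.

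Since $w_c\mat0100w_c^{-1}=-c^2\mat0010$, integration by parts in \eqref{term} replaces $\mathsf F_\nu$ by $-\iota_\nu(c)^{-2}\alpha_\nu\eta$. This produces the factors $\cJ_{p_\nu}(\alpha_\nu^2\xi\eta\,\iota_\nu(c)^{-2})$. What remains is $\chi(c)$ times
$$I(g)=\int_Fe^{-\hat\sigma(t)N}f_\chi(w_1n(t)g)\,dt=\mathbf c(\chi)W_{\chi^\vee}(g),$$
where $\mathbf c(\chi)$ is the usual intertwining constant, a quotient of gamma functions. To check the last equality, replace each $\alpha_\nu N$ by a variable $u_\nu$ and expand. Both sides satisfy $\mathsf E_\nu I=u_\nu I$, and their terms of degree zero agree. On both sides the coefficient of $\prod u_\nu^{i_\nu}$ is homogeneous under the diagonal group on the left, with exponents $p_\nu^\vee-2i_\nu$. A lowest non-zero coefficient of the difference would be killed by every $\mathsf E_\nu$. The Casimir operators of the $\mathfrak{sl}_2$ factors would then give $(p^\vee_\nu-2i_\nu+1)^2=(p^\vee_\nu+1)^2$ for each $\nu$. This is impossible, because the $p_\nu$ are not integers.

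Thus the constant term of $E$ is $W_\chi v+W_{\chi^\vee}\Phi(\chi)v$, where $\Phi(\chi)$ is encoded by $\mathbf c(\chi)K(\chi)$. In the basis $v_i$ this reads
\begin{equation}\label{Phi}
\Phi(\chi)=\ka!\,\mathbf c(\chi)\,(RK(\chi))^\t .
\end{equation}

\smallskip\noindent\emph{Continuation.}
Let $\cH$ be the space of $H^1$ sections whose constant term vanishes for $y\ge2$. In our frame, sections over the cusp are $\La$-periodic functions and the constant term is their mean. The Poincar\'e inequality on $F/\La$ therefore shows that $\cH$ embeds compactly in $L^2$. Let $\theta(y)$ be a cut-off that vanishes for $y\le1$ and equals $1$ for $y\ge2$. Consider the linear system
\begin{equation}\label{system}
(\Omega-q(\chi))\big(\theta W_\chi v+\theta W_{\chi^\vee}v'+f\big)=0,\qquad(v,v',f)\in V\times V\times\cH .
\end{equation}
It depends holomorphically on $z$, because the first two terms contribute compactly supported sections. Pairing it with $\cH$ gives a Fredholm equation, by G\aa rding's inequality and compactness. So the system is locally of finite type in the sense of \cite[\S2]{BL}.

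For $s$ near a large real number, $E$ gives a solution with any prescribed $v$, and $v'=\Phi(\chi)v$. This solution is unique. Indeed, if $v=0$ then the section in \eqref{system} is an $H^1$ eigenfunction with $\Re q(\chi)$ large, so it vanishes, and then $v'=0$ and $f=0$. By \cite[Thm.~2.3]{BL}, the solution with prescribed $v$ exists and is unique for $z$ outside a discrete subset of $\BC\setminus\BZ$, and is meromorphic in $z$.

The systems for $\chi$ and $\chi^\vee$ differ only by the exchange of $v$ and $v'$. Hence $\Phi(\chi^\vee)\Phi(\chi)=1$. Now \eqref{fe} follows from \eqref{Phi}, since $R^{-1}=R^\t=(-1)^\ka R$ and $K$ is symmetric. \qed

\section{Recovering the moments}\label{sec.moments}

Let $A=(a_{ij})$ and $B=(b_{ij})$ be reflexive, with matrices $K^A$ and $K^B$ given by \eqref{defK}. Row $0$ and column $0$ of $K$ are those of $m$. Let
$$S_{ij}=K_{ij}-K_{i0}K_{0j}/K_{00}\qquad(i,j\ge1)$$
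be the Schur complement of $K_{00}$. Put $w_0=1/\ka$ and $w_\nu=\alpha_\nu^2/p_\nu$ for $\nu\geq1$. Then
\begin{equation}\label{column}
S_{i1}=m_{i1}-\frac{m_{i0}m_{01}}{m_{00}}+\sum_{\nu=0}^nw_\nu T_\nu m_{i-1,0},
\end{equation}
and similarly for $S_{1j}$.

A lower right block of $K^{-1}$ is the inverse of the Schur complement of the remaining upper left block. So \eqref{fe} has the following consequence.
\begin{itemize}
\item[$(*)$] For a given $\ka$, if $K^A$ and $K^B$ have the same upper left block of size $l$, then their Schur complements with respect to the first $\ka+1-l$ indices agree.
\end{itemize}
We use this only for complements with respect to $\{0\}$ or $\{0,1\}$. These are defined, since $K_{00}$ and $S_{11}$ are non-zero. (If $n=2$, use the families with $p_1\ne p_2$.)

For the moment matrices of $\Ga_1$ and $\Ga_2$, $(*)$ with $\ka=l=1$ gives $S^A_{11}=S^B_{11}$. By \eqref{column}, the two groups have the same $\alpha_\nu^2$. From now on $A$ and $B$ share these non-zero constants, and we regard $w_0,\dots,w_n$ as indeterminates. Then $S_{11}$ has degree one, and so is prime in $\cK[w]$.

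\subsection{The inductive step}
In the next three lemmas we fix $d\ge1$ and assume that
$$a_{ij}=b_{ij}\quad\text{for all }i,j<d.$$
Put $\la=(b_{d0}-a_{d0})/a_{00}$ and $\la'=(b_{0d}-a_{0d})/a_{00}$, and let $E_{ij}$ be the matrix units.

\begin{lemma}\label{step1}
On the indices $\le d$, and for all values of the parameters, $S^A=S^B$ and
$$K^B=(1+\la E_{d0})K^A(1+\la'E_{0d}).$$
The same relations hold with $A$ and $B$ in place of $K^A$ and $K^B$.
\end{lemma}

\begin{proof}
The terms of \eqref{defK} that involve the parameters lower both indices. So on the indices $\le d$ we have $K^B-K^A=B-A$, and $S^B-S^A$ does not depend on the parameters. It vanishes by $(*)$ with $\ka=l=d$. The two sides of the displayed equation now have the same row $0$, the same column $0$ and the same Schur complement, so they are equal. The last assertion follows from $K^B-K^A=B-A$.
\end{proof}

\begin{lemma}\label{step2}
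For $2\le j\le d+1$ we have, in $\cK[w]$,
\begin{equation}\label{key}
S_{11}\,\big(S^B_{d+1,j}-S^A_{d+1,j}\big)=S^B_{d+1,1}S^B_{1j}-S^A_{d+1,1}S^A_{1j},
\end{equation}
and likewise with rows and columns exchanged.
\end{lemma}

\begin{proof}
Let $Z$ be the Schur complement of $K$ with respect to $\{0,1\}$. Equation \eqref{key} says that $Z^A_{d+1,j}=Z^B_{d+1,j}$. For $\ka=d+1$, this is $(*)$ with $l=d$.

For $\ka=d+2$, apply \eqref{fe} to the relation of Lemma \ref{step1} between the upper left blocks of size $d+1$. It gives
$$Z^B=(1+hE_{d+2,2})Z^A(1+h'E_{2,d+2})$$
for some meromorphic functions $h$ and $h'$. So $Z^A$ and $Z^B$ again agree on the indices $\le d+1$. Thus \eqref{key} holds for two values of $w_0$.

The terms of degree at least two in the series $\cJ$ lower both indices below $d$. Hence $S^B_{d+1,j}-S^A_{d+1,j}$ is affine in $w$, with linear part $\sum w_\nu T_\nu(b_{d,j-1}-a_{d,j-1})$. So both sides of \eqref{key} are quadratic in $w$. Their coefficients of $w_0^2$ are the images under $T_0$ of
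$$a_{00}(b_{d,j-1}-a_{d,j-1})\qquad\text{and}\qquad b_{d0}b_{0,j-1}-a_{d0}a_{0,j-1},$$
which are equal by Lemma \ref{step1}. The difference of the two sides is therefore affine in $w_0$ and vanishes at two values, so it is zero.
\end{proof}

\begin{lemma}\label{step3}
Suppose that $S_{11}$ divides both $S^B_{d+1,1}-S^A_{d+1,1}$ and $S^B_{1,d+1}-S^A_{1,d+1}$. Then $\la,\la'\in\cK_0$. Put
$$Y=\sum_{j\ge0}T^j(\la)E_{j+d,j},\qquad Y'=\sum_{j\ge0}T^j(\la')E_{j+d,j}.$$
Then $e^YA\,(e^{Y'})^\t$ is reflexive and agrees with $B$ on the indices $\le d$.
\end{lemma}

\begin{proof}
Write $S^B_{d+1,1}-S^A_{d+1,1}=hS_{11}$, where $h\in\cK$ by degrees. The coefficient of $w_\nu$ gives $T_\nu(\la a_{00})=hT_\nu a_{00}$. So $T_\nu\la=h$ for every $\nu$, and $\la\in\cK_0$. The same applies to $\la'$. The agreement with $B$ is Lemma \ref{step1}.

Left multiplication by $Y$ and right multiplication by $Y'^\t$ commute with each operator $\xi\eta T_\nu$. So the new matrix has $K=e^YK^A(e^{Y'})^\t$. It is reflexive provided that $Y(\chi)$ is meromorphic and
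\begin{equation}\label{Yfe}
Y(\chi^\vee)=-R\,Y(\chi)^\t R^\t ,
\end{equation}
and similarly for $Y'$.

For $c\in\cG_0$ we have $\chi(c)\sigma(c)^\ka=|c|^z(\sigma(c)/c)^\ka$, with $\sigma(c)/c=\pm1$. So $\la$ evaluates to a function $\la_\epsilon(z)$ that depends only on the parity $\epsilon$ of $\ka$, and $T^j\la$ evaluates to $\la_\epsilon(z-2j)$. These functions are meromorphic, since $\la=(K^B_{d0}-K^A_{d0})/K_{00}$ for $\ka=d$ and $\ka=d+1$. Entry by entry, \eqref{Yfe} is the single condition
\begin{equation}\label{lafe}
\la_\epsilon(2d-2n-z)=-(-1)^d\la_\epsilon(z).
\end{equation}

For $\ka=d$, apply \eqref{fe} to Lemma \ref{step1} and compare the $(d,0)$ entries. This gives \eqref{lafe} for $\epsilon\equiv d$. For $\ka=d+1$, Lemmas \ref{step1} and \ref{step2} give
$$S^B=\big(1+T(\la)E_{d+1,1}\big)S^A\big(1+T(\la')E_{1,d+1}\big).$$
By \eqref{fe}, the upper left block of $K(\chi^\vee)$ of size $d+1$ is $\varpi(\chi)$ times the signed reversal of $S(\chi)^{-\t}$. Comparing $(d,0)$ entries gives $\la_\epsilon(2d+2-2n-z)=-(-1)^d\la_\epsilon(z-2)$. This is \eqref{lafe} for the other parity.
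\end{proof}

\subsection{The moments agree up to a triangular change}

\begin{proposition}\label{moments}
Let $A$ and $B$ be the moment matrices of $\Ga_1$ and $\Ga_2$. There are a root of unity $\zeta$ and elements $\mu_0=1,\mu_1,\mu_2,\ldots$ of $\cK_0$ such that
\begin{equation}\label{firstcol}
b_{i0}=\sum_{j=0}^iT^j(\mu_{i-j})\,\zeta^ja_{j0}\qquad(i\ge0).
\end{equation}
\end{proposition}

\begin{proof}
Let $d_0(A)$ be the least $d$ for which $S_{11}$ does not divide $S^A_{d+1,1}$, or $\infty$ if there is none. Define $d_0(B)$ in the same way, and let $d_0$ be the smaller of the two. The change in Lemma \ref{step3} multiplies column $1$ of $S^A$ by a lower unitriangular matrix over $\cK$. So it preserves $d_0(A)$ and the class of $S^A_{d_0+1,1}$ modulo $S_{11}$. The same holds for row $1$.

Starting from $a_{00}=b_{00}$, we can apply Lemma \ref{step3} successively for all $d<d_0$. These steps preserve symmetry, since $\la=\la'$. If $d_0<\infty$, then \eqref{key} with $d=d_0$ and $j=d+1$ gives $(S^B_{d_0+1,1})^2\equiv(S^A_{d_0+1,1})^2$ modulo $S_{11}$. Hence $d_0(A)=d_0(B)$, and
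$$S^B_{d_0+1,1}\equiv\zeta^{d_0}S^A_{d_0+1,1}\pmod{S_{11}}$$
for a root of unity $\zeta$ with $\zeta^{d_0}=\pm1$. If $d_0=\infty$, put $\zeta=1$.

Now start again, with $A$ replaced by $(\zeta^{i-j}a_{ij})$. This conjugates each $K^A$ by $\mathrm{diag}(\zeta^i)$, which preserves \eqref{fe}. The hypothesis of Lemma \ref{step3} holds at every step $d\le d_0$, by the choice of $\zeta$. At a step $d>d_0$, take $j=d_0+1$ in \eqref{key}. Since $S^A_{1j}=S^B_{1j}$, the prime $S_{11}$ divides $(S^B_{d+1,1}-S^A_{d+1,1})S^B_{1j}$. It does not divide $S^B_{1j}$, so it divides the first factor. The transposed argument gives the other half of the hypothesis.

So the induction continues forever. The product of the matrices $e^Y$ converges entry by entry to a lower unitriangular matrix with entries $T^j(\mu_{i-j})$. Right multiplication by $(e^{Y'})^\t$ does not change column $0$, and \eqref{firstcol} follows.
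\end{proof}

\section{Proof of Theorem \ref{core}: from moments to horoballs}\label{sec.horo}

Enlarge $L$ to contain $\zeta$. The upper and lower \emph{densities} of a set $E\subset\cC(\Ga)$ are the upper and lower limits of $D_E(s)/D(s)$ as $s\downarrow n$, where $D_E(s)=\sum_{x\in E}|c(x)|^{-2s}$.

\subsection{Three lemmas on cusp points}
The first lemma adapts the idea of Ekedahl's sieve \cite{Ek}, in which large primes are controlled by a resultant.

\begin{lemma}\label{sieve}
There is an integer $N_0$ such that the $x\in\cC(\Ga_2)$ for which $\sigma(c)$ is coprime to $\prod_{\nu=1}^n\iota_\nu(c)$ in $\cO_L[1/N_0]$ have positive lower density.
\end{lemma}

\begin{proof}
Let $\Ga'<\Ga_2$ be generated by the squares, and let $k'$ be the invariant trace field. An upper triangular conjugation multiplies all the $c$ by one algebraic number, so in this proof we may assume that $\Ga'<\SL_2(k')$. Let $\cB(X)$ be the set of $\gamma\in\Ga'$ with $\|\gamma\|\le X$. It has $\asymp X^{2n}$ elements.

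The quotients $\SL_2(\cO_{k'}/\ell)$ of $\Ga'$, for large primes $\ell$, form a family of expanders \cite{SGV}. The corresponding covers therefore have a uniform spectral gap \cite{Br,BGS}. (The comparison needs only a Poincar\'e inequality on a fundamental domain, so it allows cusps.) By the usual lattice point estimate \cite{GN}, there is $\beta>0$ such that each residue class modulo $\ell$ contains
\begin{equation}\label{count}
\ll X^{2n}/|\SL_2(\cO_{k'}/\ell)|+X^{2n-\beta}
\end{equation}
elements of $\cB(X)$, uniformly in $\ell$.

Call a prime $\mathfrak l$ of $L$ \emph{bad} for $\gamma$ if it divides both $\sigma(c)$ and $\iota_\nu(c)$ for some $\nu\ge1$. The embeddings $\sigma$ and $\iota_\nu$ differ on $k'$. So for large $\ell$ below $\mathfrak l$, this puts $c$ in an ideal of $\cO_{k'}/\ell$ of index at least $\ell^2$. By \eqref{count}, there is $\beta'>0$ such that the number of $\gamma\in\cB(X)$ with a bad prime over some $\ell\in(P,X^{\beta'}]$ is
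\begin{equation}\label{medium}
\ll X^{2n}/P+o(X^{2n}).
\end{equation}

To deal with larger primes, fix $n(\omega)\ne I$ in $\Ga'$, and $\gamma_1\in\Ga'$ not fixing $\infty$. The lower left entry of $\gamma\,n(j\omega)\gamma_1$ is $u+ju'$, where $(u,u')$ is the image of the bottom row of $\gamma$ under a fixed invertible matrix. Away from finitely many primes, $u$ and $u'$ are coprime. A large prime that is bad for one of these elements divides some
$$\Delta_\nu=\sigma(u)\iota_\nu(u')-\sigma(u')\iota_\nu(u),$$
and it is bad for at most $n$ values of $j$ in any interval shorter than $\ell$; indeed it divides $\sigma(u+ju')$ for only one.

Modulo a prime over a completely split $\ell$, the number $\Delta_\nu$ vanishes on a proportion $O(1/\ell)$ of the residue classes. By \eqref{count}, it is therefore non-zero for all but $o(X^{2n})$ of the $\gamma\in\cB(X)$. By Lemma \ref{height}, it then has $O(1/\beta')$ prime factors over primes $\ell>X^{\beta'}$. So there is a constant $J$ such that, for almost every $\gamma\in\cB(X)$, some $\gamma\,n(j\omega)\gamma_1$ with $1\le j\le J$ has no bad prime over any $\ell>X^{\beta'}$. This gives $\gg X^{2n}$ such elements in a ball $\cB(CX)$. By \eqref{medium}, for $P$ large enough, $\gg X^{2n}$ of them have no bad prime over any $\ell>P$.

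Finally, $\|\gamma\|\asymp|c|(1+|a/c|)(1+|d/c|)$. So a double coset contains $\ll(X/|c|)^{3n/2}$ elements of $\cB(CX)$. Those with $|c|\le\varepsilon X$ account for $O(\varepsilon^{n/2}X^{2n})+O(X^n)$ elements in all. Taking $\varepsilon$ small, we obtain $\gg X^{2n}$ double cosets with $|c|\le CX$ and the required property, for every large $X$.
\end{proof}

\begin{lemma}\label{tight}
Let $v$ be a place of $L$ and let $\Ga$ be $\Ga_1$ or $\Ga_2$. The upper density of $E_t=\{x\in\cC(\Ga):|x|_v>t\}$ tends to $0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Take distinct points $y_1,\dots,y_J\in\cC(\Ga)$. Choose $\gamma_j\in\Ga$ with $\gamma_j\infty=y_j$ and with $\gamma_j^{-1}\infty$ at distance between $1$ and $C$ from $\cF$, where $C$ depends only on $\La$. For $x\in\cC(\Ga)$,
$$\gamma_jx=y_j-\frac1{c(y_j)^2(x-\gamma_j^{-1}\infty)},\qquad|c(\gamma_jx)|\le C'|c(y_j)c(x)|.$$
So the sets $\gamma_jE_t$ lie within distance $1$ of $\cF$. They are disjoint for large $t$, because $\gamma_jx$ is $v$-adically close to $y_j$. Hence
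$$D_{E_t}(s)\sum_j(C'|c(y_j)|)^{-2s}\ll D(s),$$
with a constant independent of $J$. Since $D(n)$ diverges, the lemma follows.
\end{proof}

Let $\mathbf e=(1,0)^\t$. A cusp point $x=a/c$ corresponds to the vectors $\pm(a,c)^\t\in\Ga\mathbf e$.

\begin{lemma}\label{coincide}
Let $g\in\GL_2(\BC)$. Suppose that the vectors of a subset of $\cC(\Ga_2)$ of positive upper density lie in $g\Ga_1\mathbf e$. Then $g\in\GL_2(F)$, and $\Ga_2$ is commensurable with $g\Ga_1g^{-1}$.
\end{lemma}

\begin{proof}
The matrix $g$ carries some basis of $F^2$ to another, so it lies in $\GL_2(F)$. There are $\varepsilon>0$ and arbitrarily large $X$ for which the subset has at least $\varepsilon X^{2n}$ points with $|c|\le X$. Divide $\cF$ into at most $\varepsilon X^{2n}/2$ cells of diameter $O(X^{-2})$. We find $\gg X^{2n}$ pairs of points $x\ne x'$ that share a cell. Their vectors have norm $O(X)$ and determinant $cc'(x-x')=O(1)$.

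Pairs of vectors in $\Ga_i\mathbf e$ with non-zero bounded determinant fall into finitely many $\Ga_i$-orbits. So for a sequence of $X$, there are $\gg X^{2n}$ of our pairs that are equivalent to one fixed pair under both $\Ga_2$ and $g\Ga_1g^{-1}$. A matrix is determined by its effect on a basis. Hence $H=\Ga_2\cap g\Ga_1g^{-1}$ has $\gg X^{2n}$ elements of norm $O(X)$.

If $H$ had infinite covolume, the matrix coefficients of $L^2(H\backslash G)$ would vanish at infinity \cite{HM}. Integrating the coefficient of a small bump function over the ball of radius $O(X)$ would then bound the number of these elements by $o(X^{2n})$. So $H$ is a lattice, and has finite index in both groups.
\end{proof}

\subsection{Completion of the proof}
Let $\cO=\cO_L[1/N_0]$, where $N_0$ is as in Lemma \ref{sieve} and is so divisible that $\cO$ contains the entries and the $\alpha_\nu$ of both groups. Write $\delta_1,\delta_2$ for the two functions $\delta$. For $c\in\cG$ put
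$$
P_c(\xi)=\frac1{|\La_1|}\sum_{\substack{x\in\cC(\Ga_1)\\c(x)=c}}e^{\zeta\delta_1(x)\xi},\qquad
Q_c(\xi)=\frac1{|\La_2|}\sum_{\substack{x\in\cC(\Ga_2)\\c(x)=c}}e^{\delta_2(x)\xi}.
$$
Define power series $f_r(\xi)$ by $\sum_d\mu_d\xi^d=\sum_{r\in\cG_0}f_r(\xi)[r]$. Then \eqref{firstcol} becomes
\begin{equation}\label{PQ}
Q_c(\xi)=\sum_rf_r(\xi)\,P_{c/r}(r^{-2}\xi).
\end{equation}

Let $\cS$ be the monoid generated by the values $c(x)$ that lie in $\cG_0$. Its elements lie in $\cO$. Keep only the terms of \eqref{firstcol} supported on $\cG_0$, and recall that $a_{00}$ begins with a multiple of $[1]$. Induction on $d$ shows that each $\mu_d$ is supported on $\cS$. In particular the sum \eqref{PQ} is finite.

Let $\mathcal E\subset\BC((\xi))$ be the field generated over $\BC$ by the series $e^{u\xi}$ with $u\in\cO$. We claim that $f_r\in\mathcal E$ whenever $r\in\cS$ is a unit of $\cO$. Take $c=r$ in \eqref{PQ}. Only divisors of $r$ occur, and these are units. A cusp point with unit $c(x)$ has $\delta_i(x)\in\cO$. Since $P_1\ne0$, the claim follows by induction on $|r|$.

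Now let $\tilde x\in\cC(\Ga_2)$ be one of the points of Lemma \ref{sieve}, and put $\tilde c=c(\tilde x)$. Every $r$ that contributes to \eqref{PQ} for $\tilde c$ divides $\tilde c$. As $\sigma(r)=\pm r$, it also divides $\sigma(\tilde c)$, so it is a unit. Exponentials $e^{u\xi}$ with $u$ in distinct cosets of $\cO$ in $L$ are linearly independent over $\mathcal E$. The part of $Q_{\tilde c}$ that belongs to the coset of $\delta_2(\tilde x)$ is non-zero, because its coefficients are positive. So there are a unit $r\in\cS$ and a point $x\in\cC(\Ga_1)$ with
$$\tilde c=\pm r\,c(x),\qquad\delta_2(\tilde x)\equiv\zeta r^{-2}\delta_1(x)\pmod\cO.$$
The number $\sigma(\tilde x)-\zeta r^{-2}\sigma(x)$ becomes integral on multiplication by $\sigma(\tilde c)$. By the congruence, it also does so on multiplication by $\prod_{\nu\ge1}\iota_\nu(\tilde c)$. These are coprime, so the number lies in $\cO$. Applying $\sigma^{-1}$ and putting $\zeta'=\sigma^{-1}(\zeta)$, we get
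\begin{equation}\label{match}
\tilde x=\zeta'r^{-2}x+u,\qquad u\in\cO.
\end{equation}

It remains to confine $r$ and $u$ to finite sets. Call a number \emph{$t$-bounded} if it has absolute value at most $t$ at all the infinite places and all the places over $N_0$. Only finitely many elements of $\cO$ are $t$-bounded. By Lemma \ref{tight}, for some $t$ the $t$-bounded points $\tilde x$ as above still have positive lower density. By \eqref{match}, a bounded number of them correspond to any one pair $(r,x)$.

By Lemma \ref{height}, $\Ht(r)\le|r|^C$ on $\cS$. The units of $\cO$ of height at most $X$ number $O((\log X)^{C})$, so $\sum|r|^{-2n}$ converges over the units in $\cS$. The points $\tilde x$ with $|r|>t'$ have upper density $\ll\sum_{|r|>t'}|r|^{-2n}$, and we may discard them for large $t'$. By Lemma \ref{tight} for $\Ga_1$, we may then discard those for which $x$ is not $t''$-bounded, for large $t''$.

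A set of positive lower density remains, on which $(r,u)$ takes finitely many values. One value occurs with positive upper density. For that value, the matrix $g=\mat{\zeta'/r}{ur}0r$ carries the vectors of $x$ to those of $\tilde x$. Lemma \ref{coincide} completes the proof of Theorem \ref{core}. \qed

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{samephi}, both groups have one cusp, and $\phi_1=\phi_2$ after normalizing. Suppose first that one of the invariant trace fields, say that of $\Ga_2$, is not $\BQ$. Choose $\gamma\in\Ga_2$ with $t=\tr\gamma^2$ irrational. If all the entries are algebraic, Theorem \ref{core} applies.

In general, let $\mathcal R\subset\BR$ be the finitely generated ring generated by the entries of both groups. The homomorphisms $f:\mathcal R\to\BR$ are the real points of an affine variety over $\BQ$. If $f$ is close to the inclusion, it preserves relations and parabolics, so $f(\Ga_i)$ is a lattice close to $\Ga_i$ in Teichm\"uller space. Comparing the leading terms of $\phi_1=\phi_2$ shows that the ratio of the two cusp widths is rational, so $f$ preserves it. Since $f$ also preserves each equality $c=\pm c'$, the groups $f(\Ga_1)$ and $f(\Ga_2)$ have the same scattering function.

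We can find such $f$, arbitrarily close to the inclusion, with algebraic image and with $f(t)$ irrational. Indeed, algebraic points are dense in every semialgebraic set defined over the real algebraic numbers. This suffices if $t$ is algebraic. If $t$ is transcendental, then the values $f(t)$ on any neighborhood defined over $\BQ$ form a semialgebraic set over $\BQ$ containing $t$. That set contains an interval, and we first choose an algebraic irrational value in it.

By Theorem \ref{core}, the deformed orbifolds are commensurable. They are non-arithmetic, because a non-compact arithmetic surface has invariant trace field $\BQ$. By Margulis's theorem \cite[Ch.~10]{MR}, they cover a common orbifold, whose area is at least $\pi/42$. So they have a common cover of bounded degree. There are finitely many subgroups of bounded index, and the corresponding covers vary continuously in moduli space. Letting $f$ tend to the inclusion, we find that $M_1$ and $M_2$ have a common finite cover. Margulis's theorem now gives them a common quotient. The converse was noted in Section 2.

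Suppose finally that both invariant trace fields are $\BQ$ and that one group, say $\Ga_1$, is arithmetic. Its entries have bounded denominators. Hence so do the lower left entries of $\Ga_2$. The entries of $\gamma\in\Ga_2$ are fixed linear combinations of the lower left entries of $\gamma$, $\gamma_0\gamma$, $\gamma\gamma_0$ and $\gamma_0\gamma\gamma_0$, so they too have bounded denominators. Applying this to powers shows that $\Ga_2$ has integral traces. So it is arithmetic, and both groups are commensurable with conjugates of $\SL_2(\BZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
By Lemmas \ref{samephi} and \ref{field}, Theorem \ref{core} applies after we replace $M_2$ by its mirror image if necessary. The manifolds are non-arithmetic, since $k$ is not imaginary quadratic. So they cover a common orbifold, which has one cusp.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hear}]
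The cusp shape of $K$ is not quadratic, so $K$ has no hidden symmetries \cite{NR}. By \cite[Thms.~1.4 and 1.7]{BBCW}, the oriented commensurability class of such a knot contains at most three knot complements. If it contains more than one, they are fibered and their volumes are distinct. Now apply Theorem \ref{knots}.
\end{proof}

\section{Final comments}

\subsection{Examples}
For $q\ne3,4,6$, the Hecke triangle group $G_q$ is a maximal non-arithmetic Fuchsian group with invariant trace field $\BQ(\cos2\pi/q)\ne\BQ$. By Theorem \ref{main}, the lattices in $\PSL_2(\BR)$ with the same scattering poles as $G_q$ are precisely the conjugates of its 1-cusped subgroups of finite index.

A hyperbolic twist knot with $m$ crossings has a trace field of degree $m-2$ \cite{HS}, so Corollary \ref{hear} applies for every odd $m\geq5$. It also applies to the $(-2,3,7)$-pretzel knot, whose trace field is cubic. Its two lens space surgeries give two other knot complements that cover its complement, so the bound of three is attained.

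\subsection{Isospectral pairs}
Isospectral manifolds have equal volume. So a non-arithmetic isospectral pair to which Theorem \ref{main} or Theorem \ref{knots} applies consists of two covers, of the same degree, of one 1-cusped orbifold. This is the form of the examples in \cite{GR}.

\subsection{What is not proved}
The argument needs a Galois conjugate other than the identity and complex conjugation. It therefore says nothing about non-arithmetic surfaces with invariant trace field $\BQ$. In dimension three, the scattering function records only $|c|$, and the hypothesis on $k$ is what lets us recover $c$. With several cusps, the poles give only a determinant in place of the entry $m_{00}$, and our induction cannot start. We have not settled any of these cases, or Reid's question for closed manifolds.

\end{document}
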